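\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[A calibration for the thin one-phase problem]
{A calibration for the thin one-phase problem\\ and a singular minimizer in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $s\in(0,1)$, we consider the one-phase free boundary functional of the fractional Laplacian $(-\Delta)^s$. Using the foliations by spheres of the two factors of $\R^p\times\R^q$, we construct a nonlocal calibration for it. With this tool we prove that, for every $s\in(0,1)$, there is a homogeneous minimizer in $\R^8$ with singular free boundary. For $s\geq 1/2$ this was conjectured by Engelstein, Kauranen, Prats, Sakellaris, and Sire.

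The same calibration gives, for every $s\in(0,1)$, a stable singular cone in $\R^7$. According to a conjecture of Fern\'andez-Real and Ros-Oton, no such cone exists in a lower dimension.
\end{abstract}

\maketitle

\section{Introduction}

Given $s\in(0,1)$, the \emph{fractional one-phase energy} of a function $v\geq0$ in $\R^n$ is
\[
[v]^2+\Lambda^2|\{v>0\}|,\qquad \Lambda:=\Gamma(1+s).
\]
Here $[v]^2=\langle v,v\rangle$, where
\[
\langle v,w\rangle:=\iint (v(X)-v(X'))(w(X)-w(X'))\,K(X-X')\,dX\,dX'
\]
and $K$ is the multiple of $|X|^{-n-2s}$ for which $[v]=\|(-\Delta)^{s/2}v\|_{L^2}$. Other values of $\Lambda$ amount to multiplying $v$ by a constant.

We are interested in nonnegative functions $U\in H^s_{\rm loc}(\R^n)$ that are continuous and homogeneous of degree $s$. Their energy is infinite, so one works with differences. A \emph{competitor} is a function $v\geq0$ such that $w=v-U$ belongs to $H^s(\R^n)$ and has compact support. We call $U$ a \emph{minimizer} if
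\begin{equation}\label{J}
\Jc(v):=[w]^2+2\langle U,w\rangle+\Lambda^2\int_{\R^n}\big(\one_{\{v>0\}}-\one_{\{U>0\}}\big)\,dX\geq0
\end{equation}
for all competitors. With $d$ the distance to the free boundary $\partial\{U>0\}$, the Euler--Lagrange equations are
\begin{equation}\label{EL}
(-\Delta)^sU=0\ \text{ in }\{U>0\},\qquad U/d^s=1\ \text{ at smooth points of }\partial\{U>0\}.
\end{equation}

This is also called the \emph{thin} one-phase problem. Indeed, let $\overline U(X,z)$ be the Caffarelli--Silvestre extension \cite{CS} of $U$, and let $d_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. A perturbation $W$ of $\overline U$ with bounded support and trace $w$ satisfies $d_s\int z^{1-2s}|\nabla W|^2\geq[w]^2$ and $d_s\int z^{1-2s}\nabla\overline U\cdot\nabla W=\langle U,w\rangle$. Hence \eqref{J} implies that $\overline U$ minimizes
\[
d_s\int z^{1-2s}|\nabla V|^2\,dX\,dz+\Lambda^2|\{V(\cdot,0)>0\}|
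\]
in every half-ball of $\R^{n+1}_+$.

The problem was introduced by Caffarelli, Roquejoffre, and Sire \cite{CRS}. By \cite{DS,DSS,EKPSS}, the free boundary of a local minimizer is regular outside a set of dimension at most $n-k_s^*$. Here $k_s^*\geq3$ is the first dimension in which a homogeneous minimizer can have a singular free boundary. For the classical problem, $s=1$, De Silva and Jerison \cite{DJ} found such a minimizer in $\R^7$. Cones with symmetry $O(p)\times O(q)$ were later studied by Hong \cite{H} and by Firester, Tsiamis, and Wang \cite{FTW}, and the recent preprint \cite{O} excludes singular minimizers for $s=1$ and $n\leq6$.

For $s<1$ we know of no published example of a singular minimizer, or even of a stable singular cone. Engelstein, Kauranen, Prats, Sakellaris, and Sire \cite[after Theorem 1.2]{EKPSS} conjectured that $k_s^*\leq8$ for $s\geq1/2$, and regarded the bound for $s<1/2$ as unclear. Fern\'andez-Real and Ros-Oton \cite{FR} proved that axially symmetric stable cones are flat for $n\leq5$, and conjectured that all stable cones are flat for $n\leq6$.

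In this article we prove the first conjecture, and for the whole range of orders:
\[
k_s^*\leq 8\qquad\text{for every }s\in(0,1).
\]
This is Theorem~\ref{thm:8}. The minimizer is positive exactly in the cone
\[
\{(x,y)\in\R^4\times\R^4:\ A|y|^2<(1-A)|x|^2\},
\]
for a number $A$ between $\frac12-\frac{2s}9$ and $\frac12-\frac s6$. In Theorem~\ref{thm:7} we show that $\R^7$ contains a stable singular cone for every $s\in(0,1)$, so that the dimension in the second conjecture cannot be raised. We do not decide whether this last cone is a minimizer.

Our use of foliations is loosely inspired by the calibration of Cabr\'e \cite{C} for nonlocal perimeters. A foliation puts an order on the points of space. In \cite{C} this order is used to bound the energy from below by a linear functional. After antisymmetrization, the functional becomes the integral of the nonlocal curvature of the leaves over the region where the competitor differs from the solution. Minimality then follows from a sign condition on each side, with no need for existence or regularity of minimizers.

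After a rearrangement, we obtain a bound of similar form for \eqref{J}. The foliations of $\R^p\times\R^q$ by the level sets of $|x|$ and of $-|y|$ define two derivatives of order $s$, called $T_x$ and $T_y$, each of which only sees the points that come earlier in its order. They satisfy
\[
[w]^2\geq\Lambda^2\int_{\R^n}\big((1-A)\,|T_xw|^2+A\,|T_yw|^2\big)\,dX.
\]
Replacing the squares by affine functions leads to $\Jc(v)\geq\Lambda^2\,\Cc(v)$ for competitors that are monotone in both orders. The calibration $\Cc(v)$ is an integral over the set where exactly one of $U$ and $v$ is positive. Its sign is governed by three functions of one variable, which take the place of the curvature of the leaves.

Section 2 constructs the cones. Section 3 contains the calibration and a criterion for minimality. Sections 4 and 5 treat dimensions eight and seven. No numerical computation is used.

Calibrations for nonlocal perimeters were introduced independently by Pagliari \cite{P}. Cabr\'e, Erneta, and Felipe-Navarro \cite{CEF} extended the construction of \cite{C} to semilinear equations with a field of extremals. Recently, Novaga and Paolini \cite{NP}, Palatucci \cite{Pal}, and del Pino and Wei \cite{DW} have used calibrations to obtain singular minimizing cones for the fractional perimeter. Asking only for a sign on each side of the cone is in the spirit of the sub-calibrations of De Philippis and Paolini \cite{DP}. We also rely on classical tools: separation of variables in sphero-conal coordinates, Barta's eigenvalue bounds, Riesz's rearrangement inequality \cite{LL}, and the factorization of radial Riesz potentials into one-sided fractional integrals, for which see \cite{SKM}.

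\section{A family of homogeneous solutions}

Let $p,q\geq3$, $n=p+q$, $A\in(0,1)$, and $B=1-A$. For $X=(x,y)\in\R^p\times\R^q$ we write
\[
R=\frac{|x|^2}{A},\quad S=\frac{|y|^2}{B},\quad \Omega=\{S<R\},\quad
t=\frac{\min(R,S)}{\max(R,S)},\quad \xi=1-t.
\]
Thus $\xi$ vanishes on $\partial\Omega$. For functions of one variable $\xi\in[0,1]$, the letter $t$ always means $1-\xi$.

Consider on $[0,1]$ the operator
\begin{align*}
L[s,p,q,B]f:={}&\xi t(1-B\xi)f''+\Big((1+s)t-\frac q2(1-B)\xi-\Big(2+s-\frac p2\Big)B\xi t\Big)f'\\
&-\frac s4(p-2-s)B\xi f .
\end{align*}
Its first two terms equal $\omega^{-1}(\omega\,\xi t(1-B\xi)f')'$, where $\omega=\xi^st^{q/2-1}(1-B\xi)^{-n/2}$. We need three such operators:
\[
L_0=L[-s,p,q,B],\qquad L_1=L[s,p,q,B],\qquad L_2=L[-s,q,p,A].
\]
Their weights are Jacobi weights times smooth positive functions. Hence each has a principal eigenvalue for the natural boundary conditions, and by the Rayleigh quotient it is continuous in $A$. The eigenfunction is the Frobenius solution of exponent zero at both endpoints, so it is analytic and positive on $[0,1]$. We denote the principal eigenpairs of $L_1$ and $L_2$ by
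\[
L_1h=-s\sigma_1h,\qquad L_2k=s\sigma_2k,\qquad h(0)=k(0)=1.
\]
Evaluating the equations at $\xi=0$ gives
\begin{equation}\label{slopes}
h'(0)=-\frac{s\sigma_1}{1+s},\qquad k'(0)=\frac{s\sigma_2}{1-s}.
\end{equation}

\begin{proposition}\label{prop:cone}
Assume that
\begin{equation}\label{match}
2(\sigma_1-\sigma_2)=p-1-s-(n-2)A,
\end{equation}
and let $c_0=(AB/4)^{s/2}$. Then the function
\begin{equation}\label{U}
U:=c_0\,R^{s/2}\,\xi^s\,h(\xi)\,\one_\Omega
\end{equation}
belongs to $H^s_{\rm loc}(\R^n)$, solves \eqref{EL}, and is nondecreasing in $R$ and nonincreasing in $S$. In the sense of distributions,
\begin{equation}\label{mu}
-(-\Delta)^sU=\mu:=\frac{\Lambda}{c_0\Gamma(1-s)}\,S^{-s/2}\,\xi^{-s}\,k(\xi)\,\one_{\Omega^c}.
\end{equation}
\end{proposition}

\begin{proof}
For $z>0$ put $\zeta=z^2/(AB)$. The extension operator $\Delta_X+\partial_z^2+\frac{1-2s}z\partial_z$ equals $\frac4{AB}\Dc$, where
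\[
\Dc=B\Big(R\partial_R^2+\frac p2\partial_R\Big)+A\Big(S\partial_S^2+\frac q2\partial_S\Big)+\zeta\partial_\zeta^2+(1-s)\partial_\zeta .
\]
Let $\rho$ be the larger root of $(\rho-R)(\rho-S)=\rho\zeta$, and set
\[
\xi_1=1-S/\rho,\qquad \xi_2=1-R/\rho,\qquad r=\log\rho,\qquad E=\rho(\xi_1+\xi_2-\xi_1\xi_2).
\]
These functions are smooth for $z>0$. We have $\zeta=\rho\xi_1\xi_2$ and $E\,dr=\xi_1\,dR+\xi_2\,dS+d\zeta$. With $Q(f,g)=BRf_Rg_R+ASf_Sg_S+\zeta f_\zeta g_\zeta$, differentiation gives $Q(\xi_1,\xi_2)=0$ and
\begin{gather*}
EQ(r,r)=B\xi_1+A\xi_2,\qquad EQ(r,\xi_1)=B\xi_1(1-\xi_1),\\
EQ(\xi_1,\xi_1)=\xi_1(1-\xi_1)(1-B\xi_1),\\
E\Dc r=1-s+(\tfrac p2-1)B\xi_1+(\tfrac q2-1)A\xi_2,\\
E\Dc\xi_1=(1-s)(1-\xi_1)-\tfrac q2A\xi_1+(\tfrac p2-2)B\xi_1(1-\xi_1).
\end{gather*}
The formulas for $\xi_2$ follow by exchanging $(p,B)$ and $(q,A)$. Let $H(\xi)=\xi^sh(\xi)$ and $\overline U=c_0\rho^{s/2}H(\xi_1)k(\xi_2)$. The chain rule yields
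\[
\frac{E\,\Dc\overline U}{\overline U}=\frac{L_0H}{H}+\frac{L_2k}{k}+\frac{s(1-s)}2,
\qquad
\frac{L_0H}{H}=\frac{L_1h}{h}+\frac s2\big((p-2)B-qA\big).
\]
Therefore \eqref{match} says exactly that $\Dc\overline U=0$.

At $z=0$ we have $\rho=\max(R,S)$, so $\overline U$ has continuous boundary values $U$. Both $\overline U$ and the Poisson extension of $U$ are homogeneous of degree $s$. They coincide by the maximum principle, using small multiples of the extension of $|X|^{3s/2}$ as barriers at infinity. Hence $-(-\Delta)^sU$ is the distributional limit, as $z\downarrow0$, of
\[
d_sz^{1-2s}\partial_z\overline U=\frac{2d_s}{(AB)^s}\,\frac{\zeta^{1-s}}{E}\big(\rho\partial_\rho+(1-\xi_1)\partial_{\xi_1}+(1-\xi_2)\partial_{\xi_2}\big)\overline U .
\]
This expression tends to $\mu$ off $\partial\Omega$. Its modulus is at most
\[
C\rho^{-s/2}(1-RS/\rho^2)^{-s}\leq C|X|^{-s}\xi^{-s},
\]
which is locally integrable. This proves \eqref{mu}.

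On $\partial\Omega$ we have $|\nabla(R-S)|=2\sqrt{R/(AB)}$, which gives $U/d^s=1$. Since $U\in C^s(\R^n)$ and $|\nabla U|\leq Cd^{s-1}$, the integral of $|U(X)-U(X')|^2K(X-X')$ over $|X'-X|<1$ is at most $C(1+|\log d(X)|)$. Thus $U\in H^s_{\rm loc}$.

Finally, $L_0H=-(s\sigma_2+s(1-s)/2)H$, and $\sigma_2>0$ by Lemma~\ref{lem:ode} below. If $\omega_0$ is the weight of $L_0$, it follows that $\omega_0\xi t(1-B\xi)H'$ is decreasing. It vanishes at $\xi=1$, so $H'>0$ in $(0,1)$. This gives the monotonicity of $U=c_0R^{s/2}H(1-S/R)$ in $\Omega$.
\end{proof}

All our information on $h$ and $k$ comes from the next lemma, which does not require \eqref{match}.

\begin{lemma}\label{lem:ode}
Let $L$ be $L_1$ or $L_2$, with principal eigenpair $Lg=\nu g$, $g(0)=1$. Let $f$ be smooth and positive on $[0,1]$, with $f(0)=1$.

{\rm(a)} We have $Lf/f=\nu$ at some point of $(0,1)$.

{\rm(b)} If $Lf-\nu f$ is nonnegative to the left of some point and nonpositive to its right, then $g\leq f$. With the opposite signs, $g\geq f$.

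{\rm(c)} We have $0<\sigma_1<(p-2-s)B/4$ and $\sigma_2>0$. Moreover,
\begin{align*}
\sigma_1&=m_1(1+s-\theta_1),& m_1&:=\frac{(p-2-s)B}{2qA+4+4s},\\
\sigma_2&=m_2(1-s+\theta_2),& m_2&:=\frac{(q-2+s)A}{2pB+4-4s},
\end{align*}
where $\theta_1$ and $\theta_2$ are values taken in $(0,1)$ by, respectively,
\[
\xi t\big((1-B\xi)sm_1+(2+s-\tfrac p2)B\big)\quad\text{and}\quad
\xi t\big((1-A\xi)sm_2+(\tfrac q2-2+s)A\big).
\]
\end{lemma}

\begin{proof}
With $\omega$ the weight of $L$, the integral $\int_0^\xi(Lf-\nu f)g\,\omega$ vanishes at $\xi=1$, and in $(0,1)$ it is a positive multiple of $(f/g)'(\xi)$. This gives (a) and (b). For (c), apply (a) to $f=1$, and then to $f=e^{-sm_1\xi}$ for $L_1$ and $f=e^{sm_2\xi}$ for $L_2$.
\end{proof}

\section{The calibration. A criterion for minimality}

In this section we assume \eqref{match}, and $U$ is given by \eqref{U}. We use the Riemann--Liouville derivatives
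\[
D^sf(r)=\frac{d}{dr}\int_0^r\frac{f(r')\,dr'}{\Gamma(1-s)(r-r')^s},\qquad
D_-^sf(r)=-\frac{d}{dr}\int_r^\infty\frac{f(r')\,dr'}{\Gamma(1-s)(r'-r)^s}.
\]
For functions of $\xi\in(0,1)$ we also set
\[
M_mf:=t^{(m+s)/2}\,D^s\big(t^{-(m-s)/2}f\big).
\]
Let $F$ be Gauss's hypergeometric function. Termwise differentiation and Euler's transformation give, for $\gamma\geq0$,
\begin{equation}\label{powers}
\begin{split}
D^s\xi^\gamma&=\frac{\Gamma(\gamma+1)}{\Gamma(\gamma+1-s)}\,\xi^{\gamma-s},\\
M_m\xi^\gamma&=(D^s\xi^\gamma)\,F\Big(\gamma+1-\frac{m+s}2,\,-s;\,\gamma+1-s;\,\xi\Big).
\end{split}
\end{equation}

\begin{definition}\label{def:cal}
Given two polynomials $a(\xi)$ and $b(\xi)$, let
\begin{align*}
H_-&:=\Lambda^{-1}\big(B\,M_p(\xi^sh)+A\,t^{s/2}D^s(\xi^sh)\big)-1,\\
H_+&:=D^s(t^{s/2}a)+M_qb-\frac{\xi^{-s}k}{\Gamma(1-s)},\qquad
N:=1-\frac{a^2}B-\frac{b^2}A .
\end{align*}
For $\delta\in(0,1]$, we say that ``$U$ is calibrated up to $\delta$'' if $a$ and $b$ can be chosen so that, for all $r\in(0,\delta)$,
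\begin{equation}\label{signs}
\int_0^rH_-\,t^{\frac q2-1}d\xi\geq0,\qquad
\int_0^rH_+\,t^{\frac p2-1}d\xi\geq0,\qquad
\int_0^rN\,t^{\frac p2-1}d\xi\geq0 .
\end{equation}
\end{definition}

For a competitor $v$, let $E_-=\Omega\setminus\{v>0\}$ and $E_+=\{v>0\}\setminus\Omega$. The calibration is
\begin{equation}\label{cal}
\Cc(v):=2\int_{E_-}H_-(\xi)\,dX+\frac2{c_0\Lambda}\int_{E_+}v\,S^{-s/2}H_+(\xi)\,dX+\int_{E_+}N(\xi)\,dX .
\end{equation}
The functions $H_-$ and $N$ are bounded, and $S^{-s/2}H_+(\xi)$ is locally integrable in $\R^n$. We call a competitor $v$ \emph{monotone} if $v-U$ is bounded and $v$ is a function of $(R,S)$, nondecreasing in $R$ and nonincreasing in $S$.

\begin{proposition}\label{prop:cal}
For all polynomials $a,b$ and all monotone competitors $v$, we have $\Jc(v)\geq\Lambda^2\,\Cc(v)$.
\end{proposition}

\begin{theorem}\label{thm:crit}
Assume that $U$ is calibrated up to $\delta$. Then $\Jc(v)\geq0$ for every competitor such that $E_-\cup E_+\subset\{\xi\leq\delta\}$. In particular, if $\delta=1$ then $U$ is a minimizer.
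\end{theorem}

The theorem follows from the proposition by a rearrangement. Let $v$ be a competitor with $v-U$ bounded. First replace each $v(x,\cdot)$, which has compact support, by its symmetric decreasing rearrangement. Then replace each $v(\cdot,y)$, which tends to $+\infty$, by its symmetric increasing rearrangement, obtained by turning sublevel sets into centered balls of the same measure. Call the result $v^*$.

\begin{lemma}\label{lem:rearr}
The function $v^*$ is a monotone competitor, and $\Jc(v^*)\leq\Jc(v)$.
\end{lemma}

\begin{proof}
Both steps preserve the order between functions and leave $U$ unchanged. Hence $v^*$ has both monotonicity properties. The last term of \eqref{J} does not change.

The difference $v-U$ stays bounded and compactly supported. Indeed, in each step only a bounded set of fibers is modified. In the first step their supports are uniformly bounded. In the second, all their sufficiently high sublevel sets agree with those of $U$.

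Let $K_j=\min\{j,(K-1/j)_+\}$, and use a subscript $j$ for the corresponding forms. For fixed $x,x'$, Riesz's inequality \cite[Theorem 3.7]{LL} shows that the first step does not increase
\[
\iint|v(x,y)-v(x',y')|^2K_j(x-x',y-y')\,dy\,dy'.
\]
In the second step, the same holds for fixed $y,y'$ and the functions $(M-v(\cdot,y))_+$. Since $K_j$ has compact support, for $M$ large the truncation does not affect the change of energy. Therefore $w^*=v^*-U$ satisfies
\[
[w^*]_j^2+2\langle U,w^*\rangle_j\leq[w]_j^2+2\langle U,w\rangle_j .
\]
As $U\in H^s_{\rm loc}$ and $U\leq C|X|^s$, we have $|\langle U,w^*\rangle_j|\leq C(1+[w^*]_j)$ uniformly in $j$. Thus $w^*\in H^s$, and we conclude by letting $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
The competitors $\min(v,U+M)$ have the same positivity set as $v$, and their energies tend to $\Jc(v)$ as $M\to\infty$. So we may assume that $v-U$ is bounded. The rearrangement preserves the condition $E_\pm\subset\{\xi\leq\delta\}$, so we may also assume that $v$ is monotone.

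For fixed $R$, the section of $E_-$ is an interval $\{0<\xi<r\}$ with $r\leq\delta$, on which $dy$ is a multiple of $t^{q/2-1}d\xi$. For fixed $S$, the sections of $E_+$ and of every set $\{v>c\}\setminus\Omega$ with $c>0$ are intervals of the same form, on which $dx$ is a multiple of $t^{p/2-1}d\xi$. By \eqref{signs} and the layer cake formula, the three integrals in \eqref{cal} are nonnegative. Proposition~\ref{prop:cal} finishes the proof.
\end{proof}

To prove the proposition we introduce, for functions $w(R,S)$,
\[
T_xw:=\frac{R^{1-\frac p2+\frac s2}}{c_0\Lambda}\,D^s\big(R^{\frac p2-1}w\big),\qquad
T_yw:=\frac{S^{\frac s2}}{c_0\Lambda}\,D_-^sw,
\]
where the first derivative acts on $R$ and the second on $S$. Their adjoints with respect to $dX$ are
\[
T_x^*f=\frac1{c_0\Lambda}D_-^s\big(R^{\frac s2}f\big),\qquad
T_y^*f=\frac{S^{1-\frac q2}}{c_0\Lambda}D^s\big(S^{\frac q2-1+\frac s2}f\big).
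\]

\begin{lemma}\label{lem:split}
If $w=w(R,S)\in H^s(\R^n)$ has compact support, then
\[
[w]^2\geq\Lambda^2\int_{\R^n}\big(B\,|T_xw|^2+A\,|T_yw|^2\big)\,dX .
\]
\end{lemma}

\begin{proof}
By concavity, $(\alpha+\beta)^s\geq B^{1-s}\alpha^s+A^{1-s}\beta^s$ for $\alpha,\beta\geq0$. Hence, by the Fourier transform,
\begin{equation}\label{holder}
[w]^2\geq B^{1-s}\|(-\Delta_x)^{s/2}w\|_{L^2}^2+A^{1-s}\|(-\Delta_y)^{s/2}w\|_{L^2}^2 .
\end{equation}
Now consider functions of $r=|x|^2$ in $\R^m$, $m\geq3$. The three operators $D_-^s$, $r^{1-m/2}D^sr^{m/2-1}$, and $4^{-s}(-\Delta)^s$ map $r^{-\gamma}$ to multiples of $r^{-\gamma-s}$. The factors are, respectively,
\[
\frac{\Gamma(\gamma+s)}{\Gamma(\gamma)},\qquad \frac{\Gamma(m/2-\gamma)}{\Gamma(m/2-\gamma-s)},
\]
and the product of these two. On the line $\operatorname{Re}\gamma=(m-2s)/4$ the two factors are complex conjugates. Plancherel's theorem for the Mellin transform on this line gives
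\[
4^{-s}\|(-\Delta)^{s/2}f\|_{L^2(\R^m)}^2=\int_{\R^m}\big|r^{\frac s2}D^s_-f\big|^2dx
=\int_{\R^m}\big|r^{1-\frac m2+\frac s2}D^s(r^{\frac m2-1}f)\big|^2dx
\]
for radial $f\in C_c^\infty$, and by density for radial $f\in H^s$ with compact support. We insert this in \eqref{holder}, with $r=AR$ and $r=BS$, and recall that $c_0^{-2}=4^s(AB)^{-s}$.
\end{proof}

\begin{remark}
The role of the foliation can be seen as follows. Fix $y$ and a sphere $\{R=R_1\}$ with $R_1>S$. Take as leaf the function $U+w$ that vanishes inside the sphere and satisfies $(-\Delta_x)^sw=0$ outside. It is given by $T_xw=-\one_{\{R<R_1\}}T_xU$. Its free boundary slope is proportional to $T_xU(R_1)$, and the energy of $w$ is a multiple of the integral of $|T_xU|^2$ over the region swept by the previous spheres. This parallels the relation between ordered sets in \cite[Section 3]{C}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:cal}]
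If $g$ vanishes on $(0,1)$, the change of variable $r=1/t$ gives the inversion rule $(D^sg)(1/t)=t^{1+s}D^s\big(t^{s-1}g(1/t)\big)$, with the last derivative taken in $\xi$. Using this and scaling, we find
\begin{align}
B\,T_xU+A\,T_yU&=1+H_-&&\text{in }\Omega,\label{in}\\
T_x^*(a\one_{\Omega^c})+T_y^*(b\one_{\Omega^c})-\Lambda^{-2}\mu&=(c_0\Lambda)^{-1}S^{-s/2}H_+&&\text{in }\Omega^c.\label{out}
\end{align}
Let $w=v-U$, and define
\[
\alpha=a(\xi)\one_{E_+}-B\one_{E_-},\qquad \beta=b(\xi)\one_{E_+}-A\one_{E_-}.
\]
Lemma~\ref{lem:split} gives
\begin{equation}\label{affine}
\Lambda^{-2}[w]^2\geq2\int(\alpha\,T_xw+\beta\,T_yw)-\int\Big(\frac{\alpha^2}B+\frac{\beta^2}A\Big).
\end{equation}
The last integral equals $|E_-|+\int_{E_+}(1-N)$.

If $(R,S)\in E_-$, then $v$ vanishes at $(R',S)$ for $R'<R$ and at $(R,S')$ for $S'>S$. These are the only points seen by $T_x$ and $T_y$. Hence $T_xw=-T_xU$ and $T_yw=-T_yU$ a.e.\ in $E_-$. By \eqref{in}, the contribution of $E_-$ to the first integral in \eqref{affine} is $\int_{E_-}(1+H_-)$.

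For fixed $S$, a nonempty section of $E_+$ is an interval $R_1<R<S$. On this fiber, $T_x^*(a\one_{E_+})$ is locally integrable, vanishes for $R>S$, and agrees with $T_x^*(a\one_{\Omega^c})$ for $R_1<R<S$. In addition, $w=0$ for $R<R_1$. Therefore
\[
\int_{E_+}a\,T_xw=\int w\,T_x^*(a\one_{E_+})=\int_{E_+}v\,T_x^*(a\one_{\Omega^c}).
\]
The first equality is justified by mollifying the bounded function $w$ on each fiber. In the same way, $\int_{E_+}b\,T_yw=\int_{E_+}v\,T_y^*(b\one_{\Omega^c})$.

Mollification and \eqref{mu} also give $\langle U,w\rangle=-\int_{E_+}\mu v$. The last term of \eqref{J} is $\Lambda^2(|E_+|-|E_-|)$. Adding these identities to \eqref{affine} and using \eqref{out}, we obtain $\Lambda^{-2}\Jc(v)\geq\Cc(v)$.
\end{proof}

\section{A singular minimizer in dimension eight}

In this section $p=q=4$, and
\[
A_-:=\frac12-\frac{2s}9,\qquad A_+:=\frac12-\frac s6 .
\]
The following is our main result.

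\begin{theorem}\label{thm:8}
For every $s\in(0,1)$ there exists $A\in(A_-,A_+)$ satisfying \eqref{match}, and the corresponding function \eqref{U} is a minimizer in $\R^8$. It is homogeneous of degree $s$, and its free boundary $\{A|y|^2=B|x|^2\}$ is singular at the origin. In particular, $k_s^*\leq8$.
\end{theorem}

\begin{corollary}
For all $s\in(0,1)$ and $n\geq8$, there is a minimizer in $\R^n$ whose free boundary has a singular set of dimension $n-8$.
\end{corollary}

\begin{proof}
Extend $U$ to be independent of $n-8$ new variables. By the Fourier transform, $[w]^2$ is at least the integral of the squared seminorms of the eight-dimensional slices of $w$. The other two terms of \eqref{J} are the integrals of the corresponding terms for the slices.
\end{proof}

For the theorem we need three lemmas. The first one locates the cone and bounds $h$ and $k$ by affine functions.

\begin{lemma}\label{lem:bounds}
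There exists $A\in(A_-,A_+)$ satisfying \eqref{match}. For this $A$,
\begin{align*}
h&\geq1-\frac{s\lambda}{1+s}\,\xi,&\lambda&:=\frac{(1+s)(2-s)(3+s)}{48+3s}+A_+-A,\\
k&\leq1+\frac{s\sigma}{1-s}\,\xi,&\sigma&:=\frac{(1-s)(12+7s)}{96}+A-A_- .
\end{align*}
\end{lemma}

The other two give the sign conditions on each side of the cone.

\begin{lemma}\label{lem:in}
The first inequality in \eqref{signs} holds for all $r\in(0,1)$.
\end{lemma}

\begin{lemma}\label{lem:out}
The last two inequalities in \eqref{signs} hold for all $r\in(0,1)$ with $a=B-(u+\ell)\varphi$ and $b=A+u\varphi$, where
\[
\varphi(\xi)=4\xi-5\xi^2,\qquad u=\frac{s(2-s)}{12},\qquad \ell=\frac23(2+s)u^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:8}]
By the three lemmas, $U$ is calibrated up to $\delta=1$. We apply Theorem~\ref{thm:crit}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bounds}]
Let $A\in[A_-,A_+]$, $P_1=s(2-s)/4$, and $P_2=s(2+s)/4$. For $\kappa>0$,
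\begin{align}
L_1(1-\kappa\xi)&=-(1+s)\kappa+\big(\kappa(1+s+2A+sB)-P_1B\big)\xi-\kappa B(s-P_1)\xi^2,\label{L1}\\
L_2(1+\kappa\xi)&=(1-s)\kappa+\big(P_2A-\kappa(3-s-(2+s)A)\big)\xi-\kappa A(s-P_2)\xi^2.\label{L2}
\end{align}
Both right-hand sides are concave in $\xi$. If $\kappa$ cancels the linear term in \eqref{L2}, then $L_2(1+\kappa\xi)\leq(1-s)\kappa$. Lemma~\ref{lem:ode}(a) then gives
\begin{equation}\label{s2}
\sigma_2\leq\frac{(1-s)(2+s)A}{4(3-s-(2+s)A)} .
\end{equation}

\emph{Existence of $A$.} Condition \eqref{match} reads $\sigma_1-\sigma_2=3(A_+-A)$. In Lemma~\ref{lem:ode}(c) we now have $\theta_1,\theta_2\geq0$. At $A=A_-$ this gives
\[
\sigma_1-\sigma_2\leq(1+s)m_1-(1-s)m_2=\frac{216s-47s^3}{4(324-25s^2)}<\frac s6=3(A_+-A_-).
\]
At $A=A_+$ we have $m_1=(2-s)/16$ and $\theta_1\leq s(m_1+B)/4\leq s/4$. Together with \eqref{s2}, this gives
\[
\sigma_1\geq\frac{(2-s)(4+3s)}{64}>\frac{(1-s)(2+s)}{4(4-s)}\geq\sigma_2 .
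\]
By continuity, \eqref{match} has a solution in $(A_-,A_+)$.

\emph{The bound for $k$.} Take $f=1+\kappa\xi$ with $\kappa=s\sigma_2/(1-s)$. By \eqref{L2}, $L_2f-s\sigma_2f$ is concave and vanishes at $0$. Hence $k\leq f$ by Lemma~\ref{lem:ode}(b). On $[A_-,A_+]$, the derivative in $A$ of the right-hand side of \eqref{s2} is at most
\[
\frac{9(1-s)(2+s)}{(3-s)(4-s)^2}\leq1 .
\]
Its value at $A_-$ is
\[
\frac{(1-s)(18+s-4s^2)}{4(36-19s+4s^2)}\leq\frac{(1-s)(12+7s)}{96}.
\]
Thus $\sigma_2\leq\sigma$.

\emph{The bound for $h$.} Take $f=1-\kappa\xi$ with $\kappa=P_1B/Y<1$, where $Y=1+(2+s)A+s/8$. We have $s\sigma_1\leq P_1B$ and $P_1B\geq s/8$. By \eqref{L1}, the derivative of $L_1f+s\sigma_1f$ at $\xi=1$ is
\[
\kappa\big(1+(2+s)A+2P_1B-s\sigma_1\big)-P_1B\geq0 .
\]
Being concave, $L_1f+s\sigma_1f$ is therefore nondecreasing on $[0,1]$. Lemma~\ref{lem:ode}(b) gives $h\geq f$.

It remains to see that $(1+s)\kappa/s=(1+s)(2-s)B/(4Y)$ is at most $\lambda$. This holds at $A_+$, where $Y\geq2+s/8$. On $[A_-,A_+]$ we have $Y\geq11/6$, so the derivative in $A$ has modulus $(1+s)(2-s)(3+9s/8)/(4Y^2)<1$. The bound follows.
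\end{proof}

The next two proofs use an elementary observation. Let $g=\sum_{j\geq1}g_j\xi^j$ on $[0,1)$, and let $\omega>0$ be a weight with $g\omega$ integrable. Then
\begin{equation}\label{rule}
g_1\geq0,\quad g_j\leq0\ \ (j\geq3),\quad \int_0^1g\,\omega\geq0
\quad\Longrightarrow\quad \int_0^rg\,\omega\geq0\ \text{ for all }r .
\end{equation}
Indeed, $g/\xi$ is concave and nonnegative at $0$, so $g$ can change sign only once, from positive to negative.

We also write $t^{s/2}=1-\sum_{j\geq1}e_j\xi^j$. Here $e_j>0$, and
\begin{equation}\label{ej}
\frac{e_j}{e_{j-1}}=\frac{j-1-s/2}j\geq\frac12,\qquad \frac{e_{j-2}}{e_{j-1}}\geq1+\frac1{j-2}\qquad\text{for }j\geq3 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:in}]
If $f\geq0$ and $\psi\geq0$ is nonincreasing, an integration by parts shows that $\int_0^r\psi\,D^sf\geq0$. Hence $\int_0^rH_-\,t\,d\xi$ does not increase when $h$ is replaced by its lower bound from Lemma~\ref{lem:bounds}. By \eqref{powers} and the signs of the terms of the two series,
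\begin{align*}
\Lambda^{-1}M_4\xi^s&=F(\tfrac s2-1,-s;1;\xi)\geq1+s(1-\tfrac s2)\xi,\\
\Lambda^{-1}M_4\xi^{1+s}&=(1+s)\,\xi\,F(\tfrac s2,-s;2;\xi)\leq(1+s)\,\xi\,(1-\tfrac{s^2}4\xi).
\end{align*}
So it suffices to apply \eqref{rule}, with weight $t$, to
\[
g=Bs\Big(1-\frac s2\Big)\xi-A(1-t^{s/2})-s\lambda\xi\Big(B\Big(1-\frac{s^2}4\xi\Big)+At^{s/2}\Big).
\]

For $j\geq3$ we have $g_j=A(s\lambda e_{j-1}-e_j)\leq0$, because $\lambda\leq\frac9{48}+\frac1{18}<\frac12$. Next,
\[
\frac{g_1}s=B\Big(1-\frac s2\Big)-\frac A2-\lambda,\qquad
\frac6s\int_0^1g\,t\,d\xi=B\Big(1-\frac s2\Big)-\frac{3A}{4+s}-\lambda(1-s\Phi),
\]
where, using $A\geq A_-$,
\[
\Phi=\frac{sB}8+\frac{(10+s)A}{(4+s)(6+s)}\geq\frac{sB}8+\frac{5A}{16}\geq\frac5{32}-\frac s{144}+\frac{s^2}{36}>\frac3{20}.
\]
Replace $\Phi$ by $3/20$. Both expressions are then affine and nonincreasing in $A$, so it is enough to evaluate them at $A_+$. The first one is at least
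\[
\frac{3-s^2}{12}-\frac{6+5s-2s^2-s^3}{48}=\frac{(1-s)(6+s-s^2)}{48}\geq0 .
\]
The second one equals
\[
\frac{6+8s-5s^2-s^3}{12(4+s)}-\frac{(6+5s-2s^2-s^3)(20-3s)}{60(16+s)}
=\frac{s(1-s)(74+2s^2+s^3)}{20(4+s)(16+s)}\geq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:out}]
\emph{Step 1: the condition on $N$.} Since $\ell/u\leq2s/9$, we have $(1+\ell/u)^2\leq1+s/2$. Also $B\geq1/2$ and $1/(AB)\leq324/(81-16s^2)\leq4+s$. Hence
\[
\frac{(u+\ell)^2}B+\frac{u^2}A\leq u^2\Big(\frac1{AB}+\frac s{2B}\Big)\leq(4+2s)u^2=3\ell .
\]
It follows that $N\geq\ell(2\varphi-3\varphi^2)$. We conclude by the identity
\[
\int_0^r(2\varphi-3\varphi^2)\,t\,d\xi=\tfrac12r^2(1-r)^2(8-28r+25r^2),
\]
whose last factor has negative discriminant.

\emph{Step 2: a power series.} Define a linear map on polynomials by
\[
Z\xi^i=\xi^i\,F(i-1-\tfrac s2,-s;i+1;\xi).
\]
By \eqref{powers}, $M_4=D^sZ$. Thus the bound for $k$ gives $H_+\geq D^sW$, where
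\[
W:=t^{s/2}a+Zb-1-s\sigma\xi=\sum_{j\geq1}W_j\xi^j .
\]
The coefficients of $g=\xi^sD^sW$ have the same signs as the $W_j$. We check the three hypotheses of \eqref{rule} for this $g$, with weight $t\xi^{-s}$.

\emph{Step 3: signs of the coefficients.} We have
\[
\frac{W_1}s=A\Big(1+\frac s2\Big)-\frac B2-\sigma-\frac{4\ell}s,\qquad \frac{4\ell}s\leq\frac{4-s^2}{54}.
\]
The first expression increases with $A$. Evaluating it at $A_-$,
\[
\frac{W_1}s\geq\frac18-\frac s{32}-\frac{11s^2}{288}-\frac{4-s^2}{54}=\frac{44-27s-17s^2}{864}\geq0 .
\]
Now let $j\geq3$, and put $f_i=|(-s)_i|/i!\leq s/i$, where $(\cdot)_i$ is the Pochhammer symbol. The coefficient of $\xi^j$ is negative in $Z1$. It equals $e_{j-1}f_{j-1}/j$ in $Z\xi$, and $-4e_{j-1}f_{j-2}/(sj)$ in $Z\xi^2$. Therefore
\[
W_j\leq-Be_j-(u+\ell)(5e_{j-2}-4e_{j-1})+\frac{ue_{j-1}}j\Big(4f_{j-1}+\frac{20f_{j-2}}s\Big).
\]
By \eqref{ej} and $u\leq1/12$, we have $Be_j\geq3ue_{j-1}$ and
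\[
\frac{W_j}{ue_{j-1}}\leq-3-\Big(1+\frac5{j-2}\Big)+\frac23+\frac{20}{3(j-2)}<0 .
\]

\emph{Step 4: the total integral.} Let
\[
I(f):=\Gamma(3-s)\int_0^1t\,D^sf\,d\xi=(2-s)\int_0^1t^{1-s}f\,d\xi .
\]
We must show that $I(W)\geq0$. We have $I(\xi^j)=j!/(3-s)_j$ and
\[
I(t^{s/2})=1-\frac s{4-s},\qquad I(t^{s/2}\varphi)=\frac J2,\qquad J:=\frac{32(2-s)(3-s)}{(4-s)(6-s)(8-s)} .
\]
Put $G:=I(Z1)=F(-1-\frac s2,-s;3-s;1)$. Gauss's summation formula gives $I(Z\xi^i)=2G/((i+1)(i+2))$, and so $I(Z\varphi)=G/2$. With $G_1:=(3-s)(G-1)/s$, we obtain $\frac{3-s}sI(W)=\Psi_0+\Psi_1$, where
\[
\Psi_0=AG_1-B\,\frac{3-s}{4-s}-\sigma,\qquad
\Psi_1=\frac u2\,G_1+\frac{3-s}{2s}\big(u(1-J)-\ell J\big).
\]

We first estimate $G_1$. The series for $G$ is $1+\gamma_1-\sum_{j\geq2}\gamma_j$, with positive $\gamma_j$ given by
\[
\gamma_1=\frac{s(1+s/2)}{3-s},\qquad \frac{\gamma_2}{\gamma_1}=\frac{s(1-s)}{4(4-s)},\qquad
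\frac{\gamma_{j+1}}{\gamma_j}=\frac{(j-1-s/2)(j-s)}{(j+1)(j+3-s)}\quad(j\geq2).
\]
The last ratio is at most $2/15$ for $j=2$, and at most $(j-1)/(j+3)$ in general. Hence
\[
\sum_{j\geq3}\gamma_j\leq\gamma_3\sum_{j\geq3}\frac{120}{(j-1)j(j+1)(j+2)}=\frac53\gamma_3\leq\frac29\gamma_2 .
\]
Consequently
\[
G_1\geq1+\frac s2-\eta,\qquad \eta:=\frac{11}{36}\,\frac{1+s/2}{4-s}\,s(1-s)\leq\frac{s(1-s)}6 .
\]
Since $28s^2-43s+18>0$, we have $A_-(1+s/2)/(4-s)\leq1/7$, and thus $A_-\eta\leq\frac2{45}s(1-s)$.

The quantity $\Psi_0$ increases with $A$. We evaluate it at $A_-$ and use $\frac{3-s}{4-s}\leq\frac34-\frac s{16}$. This gives
\begin{equation}\label{psi0}
\Psi_0\geq-\frac s{18}-\frac{7s^2}{288}-\frac2{45}s(1-s)\geq-\frac s{10}+\frac{s^2}{50}.
\end{equation}

For $\Psi_1$ we use
\[
\frac{1-J}s=\frac{56-14s-s^2}{(4-s)(6-s)(8-s)}\geq\frac{7+2s}{24},
\]
which is equivalent to $8s+58s^2-29s^3+2s^4\geq0$. It implies $(3-s)J\leq3(1-s/2)$. Therefore
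\begin{align*}
\Psi_1&\geq u\,\frac{45+7s+2s^2}{48}-\frac{(4-s^2)u^2}{2s}\\
&=\frac{s(58+s-3s^2-10s^3+2s^4)}{576}\geq\frac{s(58-10s)}{576}>\frac s{10}-\frac{s^2}{50}.
\end{align*}
Together with \eqref{psi0}, this shows that $I(W)>0$.
\end{proof}

\section{A stable cone in dimension seven}

For $p=4$ and $q=3$ the sign conditions still hold near the free boundary. This is enough for stability under domain variations, which is the notion used in \cite{FR}.

\begin{theorem}\label{thm:7}
Let $p=4$, $q=3$, and $s\in(0,1)$. There exist $A\in(0,1)$ satisfying \eqref{match} and $\delta>0$ such that the solution \eqref{U} in $\R^7$ has the following properties.

{\rm(a)} $\Jc(v)\geq0$ for every competitor whose positivity set agrees with $\Omega$ in $\{\xi>\delta\}$.

{\rm(b)} For every $\Theta\in C_c^\infty(\R^7;\R^7)$ there is a constant $C$ such that
\[
\Jc\big(U\circ({\rm id}+\varepsilon\Theta)\big)\geq-C|\varepsilon|^7\qquad\text{for all small }\varepsilon .
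\]
In particular, $U$ is stable.
\end{theorem}

\begin{proof}
(a) Take $a=B$ and $b=A$, so that $N=0$. By \eqref{slopes} and \eqref{powers},
\[
H_-=\frac s2C_1\xi+O(\xi^2),\qquad \Gamma(2-s)\,\xi^sH_+=\frac s2C_2\xi+O(\xi^2),
\]
where
\[
C_1=(2-s)B-A-2\sigma_1,\qquad C_2=(1+s)A-B-2\sigma_2 .
\]
Condition \eqref{match} is equivalent to $C_1=C_2$. By Theorem~\ref{thm:crit}, it suffices to find $A$ with $C_1=C_2>0$. Set
\[
A_0=\frac{13-5s}{22}<A_1=\frac{2-s}{3-s}.
\]

We claim that $C_1>0$ for $A\in(0,A_0]$. In Lemma~\ref{lem:ode}(c) we have $\theta_1\geq0$, and so
\[
(3A+2+2s)\,C_1\geq(2-s)(1-A)(3A+1+s)-A(3A+2+2s).
\]
The right-hand side is concave in $A$ and positive at $A=0$. At $A_0$ it equals $(19+225s-153s^2-35s^3)/484>0$. This proves the claim.

Next, we claim that $C_2>0$ for $A\in[A_0,A_1]$. Here $B\geq1/(3-s)$ and $A\leq2/3$, and hence
\[
m_2\leq\frac{(1+s)(3-s)A}{4(5-4s+s^2)}\leq\frac A2,\qquad \theta_2\leq\frac{sA}4\leq\frac s6 .
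\]
It follows that
\begin{align*}
\frac{C_2}A&\geq1+s-\frac{9+5s}{13-5s}-\frac{(1+s)(3-s)(6-5s)}{12(5-4s+s^2)}\\
&=\frac{6+s(117-203s+131s^2-35s^3)}{12(13-5s)(5-4s+s^2)} .
\end{align*}
This is positive, because the cubic is at least $117-203s+96s^2$, which has no real root.

For small $A$ we have $C_2<0<C_1$. At $A_1$ we have $C_1=-2\sigma_1<0<C_2$. So $C_1=C_2$ at some $A\in(0,A_1)$, and by the two claims the common value is positive.

(b) Let $v=U\circ({\rm id}+\varepsilon\Theta)$ and $\tau=|\varepsilon|\,\|\Theta\|_\infty$. Regard $U$ as a function of $(|x|,|y|)$, and put
\[
U_\pm=U\big((|x|\pm\tau)_+,(|y|\mp\tau)_+\big).
\]
Then $U_-\leq v\leq U_+$. The rearrangements leave $U_\pm$ unchanged, so $U_-\leq v^*\leq U_+$ as well. Thus the sets $E_\pm$ of $v^*$ lie within distance $C\tau$ of $\partial\Omega$.

Compute $\Cc(v^*)$ by sections, as in the proof of Theorem~\ref{thm:crit}. The sections contained in $\{\xi\leq\delta\}$ give a nonnegative contribution. The remaining ones lie in a ball of radius $C\tau/\delta$ about the origin, where $v^*\leq C(\tau/\delta)^s$. Since $H_-$ is bounded and $S^{-s/2}H_+(\xi)$ is locally integrable and homogeneous of degree $-s$, their contribution is $O(\tau^7)$. Lemma~\ref{lem:rearr} and Proposition~\ref{prop:cal} complete the proof.
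\end{proof}

\begin{thebibliography}{99}

\bibitem{C} X. Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{CEF} X. Cabr\'e, I. U. Erneta, J.-C. Felipe-Navarro, \emph{A Weierstrass extremal field theory for the fractional Laplacian}, arXiv:2211.16536.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).

\bibitem{CS} L. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem{DP} G. De Philippis, E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009).

\bibitem{DJ} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).

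\bibitem{DS} D. De Silva, O. Savin, \emph{Regularity of Lipschitz free boundaries for the thin one-phase problem}, J. Eur. Math. Soc. 17 (2015).

\bibitem{DSS} D. De Silva, O. Savin, Y. Sire, \emph{A one-phase problem for the fractional Laplacian: regularity of flat free boundaries}, Bull. Inst. Math. Acad. Sin. 9 (2014).

\bibitem{DW} M. del Pino, J. Wei, \emph{Minimality of the Simons cone and entire minimal graphs for the fractional perimeter}, arXiv:2612.00928.

\bibitem{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, \emph{Minimizers for the thin one-phase free boundary problem}, Comm. Pure Appl. Math. 74 (2021); arXiv:1907.11604.

\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, \emph{Stable cones in the thin one-phase problem}, Amer. J. Math. 146 (2024); arXiv:2009.11626.

\bibitem{FTW} B. Firester, R. Tsiamis, Y. Wang, \emph{Stability inequalities for one-phase cones}, arXiv:2601.16966, and \emph{Area-minimizing capillary cones}, arXiv:2601.18794.

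\bibitem{H} G. Hong, \emph{The singular homogeneous solutions to one phase free boundary problem}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{LL} E. H. Lieb, M. Loss, \emph{Analysis}, second edition, American Mathematical Society, 2001.

\bibitem{NP} M. Novaga, E. Paolini, \emph{Fractional minimality of the Simons cone for $s$ close to $1$}, arXiv:2611.32338.

\bibitem{O} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.

\bibitem{P} V. Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{Pal} G. Palatucci, \emph{A singular Lawson cone minimizing the fractional perimeter in dimension seven}, arXiv:2611.33496.

\bibitem{SKM} S. G. Samko, A. A. Kilbas, O. I. Marichev, \emph{Fractional Integrals and Derivatives}, Gordon and Breach, 1993.

\end{thebibliography}

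\end{document}
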